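\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Hur}{\mathcal{H}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\G}{\Gamma}
\newcommand{\p}{\rho}
\newcommand{\e}{\varepsilon}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\xb}{\bar{\xi}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title{On quaternionic hyperbolic reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the isometry group of the selfdual lattice of signature
$(n,1)$ over the Hurwitz integers is generated by reflections for every
$n\le32$. So quaternionic hyperbolic $n$-space admits a reflection group
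of finite covolume for all these $n$. The largest dimension previously
known was~$7$. The proof replaces covering radius arguments by Siegel's
mean value formula and the spectral gap of ${\rm Sp}(n,1)$.
\end{abstract}

\maketitle

In which dimensions does a hyperbolic space admit a discrete reflection
group of finite covolume? In the real case the dimension is bounded
\cite{prokhorov}, and the highest known example is Borcherds' in
dimension~21 \cite{borcherds}. Allcock \cite{new,leech} found a complex
example in dimension~13, and quaternionic examples in dimensions 1, 2, 3,
5 and~7. The last of these comes from the Leech lattice, and was studied
further by Basak \cite{basak}. Mark, Paupert and Polletta \cite{mpp}
proved by computer that the full Hurwitz modular group in dimension~2 is
generated by reflections. Their account of the subject lists no
quaternionic example beyond dimension~7, and we know of none. Allcock's
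proofs need a definite lattice of very small covering radius, and the
supply of these ends with the Leech lattice. We will show that the supply
of reflection groups goes on much longer.

Let $\Hur$ be the ring of Hurwitz integers in the quaternions $\HH$, and
let $L_n$ be the right module $\Hur^{n+1}$ with the Hermitian form
$$
\ip{x}{y}=-\bar x_0y_0+\bar x_1y_1+\dots+\bar x_ny_n .
$$
Its isometry group is arithmetic, so it acts with finite covolume on
quaternionic hyperbolic $n$-space. A reflection means a nontrivial
isometry fixing pointwise the orthogonal complement of a vector of
positive norm.

\begin{theorem}
\label{main}
For $1\le n\le32$, the group $\aut L_n$ is generated by reflections. In
particular, quaternionic hyperbolic $n$-space admits a discrete
reflection group of finite covolume for every $n\le32$.
\end{theorem}

We start from the key step in Allcock's treatment of the $Y_{555}$ group
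\cite[lemma~8]{y555}, which goes back to \cite{new,leech}. The
reflections in two roots that differ by a null vector compose to an
isometry that rotates the null vector, and ratios of such isometries
generate a Heisenberg group. As in \cite{y555}, the aim is then to show
that the reflection group, which is normal, is transitive on an orbit and
contains a stabilizer. The new part is the proof of transitivity. The
Heisenberg group shows that any two nearby roots are equivalent. Counting
triangles shows that \emph{most} pairs of roots at a much larger distance
are equivalent. The spectral gap shows that this is impossible unless all
roots are equivalent. The use of the gap to detect lattices is due to
Corlette \cite{corlette}. Our second moment estimates are in the style of
Rogers \cite{rogers}, and the triangle argument resembles the
self-correction of \cite{blr}.

Section~\ref{sec-lattices} fixes notation, and section~\ref{sec-null}
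treats nearby roots and the cases $n\le3$. Section~\ref{sec-mean} collects
the analytic tools, which section~\ref{sec-low} applies to $4\le n\le7$.
Section~\ref{sec-triangles} counts triangles, and section~\ref{sec-gen}
finishes the proof. All numerical values can be checked with a
calculator.

\section{Hurwitz lattices}
\label{sec-lattices}

As a lattice in $\HH$, the ring $\Hur$ has covolume $1/2$ and covering
radius $1/\sqrt2$. Its Euclidean dual is the ideal $\pp=(1+i)\Hur$, of
index~4. It has $1$, $24$, $24$, $96$ and $24$ elements of norms
$0,\dots,4$. The units of order~3 generate the unit group, and every
element of norm~4 is twice a unit. The letter $\xi$ always denotes a unit
of order~6, so $\xi+\xb=1$. Since the units are the vertices of a
24-cell,
\begin{equation}
\label{eq-unit}
\text{every $b\in\Hur$ has a unit multiple with }\re b\ge|b|/\sqrt2 .
\end{equation}
We will combine this with the fact that $\re b\in\frac12\Z$.

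Write $L=L_n$, $\G=\aut L$ and $|x|^2=\ip xx$. For a nonnull $r\in L$ and a
unit $u$, put
$$
s_{r,u}(x)=x-r(1-u)\ip rx/|r|^2 .
$$
This fixes $r^\perp$ and sends $r$ to $ru$. It lies in $\G$ if
$|r|^2=\pm1$, or if $|r|^2=\pm2$ and $u=-1$. Short and long roots are
vectors of norms 1 and~2. We define $R$ as the group generated by the
reflections $s_{r,u}\in\G$ in short and long roots; it is normal in $\G$.
We call two short roots equivalent if they lie in the same $R$-orbit. A
short root is equivalent to its unit multiples.

Up to isometry, $L_n$ is the only selfdual Hurwitz lattice of signature
$(n,1)$; see \cite{new}, or use strong approximation. So $\G$ is
transitive on short roots, and the stabilizer of one is $\aut L_{n-1}$.
Most of our work goes into proving that all short roots are equivalent.

\section{Null vectors; nearby roots}
\label{sec-null}

\begin{lemma}
\label{lem-negative}
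Suppose $w\in L$ has norm $-1$ and $\ip ew=1$ for some short root $e$.
Then $s_{w,u}\in R$ for every unit $u$.
\end{lemma}

\begin{proof}
On the plane with basis $e,w$, the isometries $s_{e,\xi}$ and $s_{w,\xb}$
have matrices
$$
\begin{pmatrix}\xi&\xi-1\\0&1\end{pmatrix}
\quad\text{and}\quad
\begin{pmatrix}1&0\\1-\xb&\xb\end{pmatrix}
$$
over the commutative ring $\Z[\xi]$. Their product has determinant~1 and
trace~0, so $(s_{e,\xi}s_{w,\xb})^4=1$. Reducing modulo $R$ gives
$s_{w,\xb}^4\in R$. As $\xi$ varies, $\xb^4$ runs over the units of
order~3, and $u\mapsto s_{w,u}$ is a homomorphism.
\end{proof}

For a primitive null vector $\p$, let $U$ be the group of elements of $\G$
that fix $\p$ and act trivially on $\p^\perp/\p\Hur$. Any $v$ with
$\ip\p v=1$ spans a selfdual plane with $\p$, whose complement maps
isometrically onto $\p^\perp/\p\Hur$. Therefore $U$ is simply transitive
on the set of such $v$ having a given norm. Adding multiples of $\p$ to
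$v$ shows that every norm occurs. The next lemma is our version of
\cite[lemma~8]{y555}.

\begin{lemma}
\label{lem-heisenberg}
For every primitive null vector $\p$ we have $U\subseteq R$.
\end{lemma}

\begin{proof}
Choose a short root $e$ with $\ip\p e=1$. The map $T\mapsto Te-e$ induces
a homomorphism from $U$ onto $\p^\perp/\p\Hur$. Its kernel consists of the
transvections
$$
T_z:x\mapsto x+\p z\ip\p x,\qquad z\in\Z i+\Z j+\Z k .
$$
The vector $e+\p\xi$ is a long root, and
$\phi=s_{e,\xi}\,s_{e+\p\xi,-1}\in R$ satisfies
$$
\phi(\p)=\p\xb,\qquad \phi(e)=e\xb-\p(1+\xi).
$$
It is trivial on the complement of $e$ and $\p$. So conjugation by $\phi$
multiplies the image of $T\in U$ by $\xi$, and sends $T_z$ to
$T_{\xb z\xi}$. All commutators $[\phi,T]$ lie in $R$. Since $\xi-1$ is a
unit, $R\cap U$ maps onto $\p^\perp/\p\Hur$. Taking $\xi=(1+i+j+k)/2$, we
also see that $R$ contains $T_{i-j}$ and $T_{j-k}$.

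The vector $w=\p-e$ has norm $-1$ and is orthogonal to $e$.
Lemma~\ref{lem-negative} applies to it, using the short root $e(1+i)-w$.
So $R$ contains $s_{e,\xi}s_{w,\xi}\phi$, which is $T_{1-2\xi}$. Letting
$\xi$ vary gives all the $T_{\pm i\pm j\pm k}$. Together with $T_{i-j}$ and
$T_{j-k}$, these generate all the $T_z$.
\end{proof}

\begin{lemma}
\label{lem-near}
Short roots $e,e'$ with $|\ip e{e'}|\le2$ are equivalent.
\end{lemma}

\begin{proof}
Put $b=\ip e{e'}$, and scale $e'$ so that \eqref{eq-unit} holds. If $b=0$
then the reflection in the long root $e-e'$ exchanges them. If $|b|=1$
then $b=1$, and one checks that
$s_{e',\xi}(e)=-s_{e,\xb}(e')\,\xb$.

If $|b|^2=2$ then $\re b=1$. So $\p=e'-e$ is null, and
$\ip\p e=\ip\p{e'}$ is a unit. Apply lemma~\ref{lem-heisenberg}.

If $|b|^2=3$ then $\re b=3/2$, so $b=2-\xi$ for some $\xi$. The vector
$w=(e'-e)\xi$ has norm $-1$ and $\ip ew=1$. Also $s_{w,\xi}(e)=e'$. Apply
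lemma~\ref{lem-negative}.

If $|b|^2=4$ then $b=2$. Now $w=e'-e$ has norm $-2$, and $s_{w,-1}(e)=e'$.
On the plane with basis $e,w$, the isometry $g=s_{e,\xi}s_{w,-1}$ has
matrix
$\bigl(\begin{smallmatrix}2\xi-1&1-\xi\\1&-1\end{smallmatrix}\bigr)$,
with trace $2\xi^2$ and determinant $\xi^4$. So $g^3$ is unipotent on this
plane and trivial on its complement. It therefore lies in the group $U$ of
some null vector, hence in $R$. Reducing modulo $R$ gives
$s_{w,-1}=s_{w,-1}^3\in R$.
\end{proof}

The smallest cases yield to the height reduction of \cite{new}.

\begin{lemma}
\label{lem-small}
If $1\le n\le3$ then all short roots are equivalent.
\end{lemma}

\begin{proof}
Let $\p=(1,1,0,\dots)$ and $e=(0,1,0,\dots)$, so
$\p^\perp/\p\Hur\cong\Hur^{n-1}$. Given a class of short roots, choose $v$
in it with $h=\ip\p v$ as small as possible. If $h$ is a unit then $v$ is
equivalent to $e$ by lemma~\ref{lem-heisenberg}. If $h=0$ then $v$ differs
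by a multiple of $\p$ from a short root orthogonal to $e$ and $\p$, and
lemma~\ref{lem-near} applies twice.

Suppose $|h|>1$, and consider null vectors $\p'$ with $\ip\p{\p'}=1$. Each
is a unit multiple of an $R$-image of $\p$, because $s_{e,\xi}(\p)$ has
unit inner product with $\p$ and $U\subseteq R$. The covering radius of
$\Hur^{n-1}$ is at most~1, so we may choose $\p'$ with
$0\le|vh^{-1}-\p'|^2\le1$. Expanding gives
$|\re\ip{\p'}{vh^{-1}}|<1/2$. After applying some $T_z$ to $\p'$, the
imaginary part of $\ip{\p'}{vh^{-1}}$ has norm at most $3/4$. Then
$|\ip{\p'}v|<|h|$, contrary to the choice of $v$.
\end{proof}

\section{Mean values; the spectral gap}
\label{sec-mean}

Given $h\in\Z$ and a coset $C$ of a sublattice $M$ of $L$, let $\chi(x)$
be the average of $\exp\bigl(2\pi\sqrt{-1}\,x(|v|^2-h)\bigr)$ over
$v\in C$, for $x\in\Q/\Z$. The singular series is $\Sg=\sum_x\chi(x)$. For
the norm form of $\Hur$, and $x$ of denominator $q$, we have
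$|\chi(x)|=q^{-2}$ or $2q^{-2}$ according as $q$ is odd or even. So if $M$
has a selfdual summand of rank $l\ge4$ at every prime, then
\begin{equation}
\label{eq-singular}
|\chi(\tfrac12)|\le2^{-l},\qquad
|\Sg-1-\chi(\tfrac12)|\le4\cdot8^{-l}.
\end{equation}
We write $\Sg_n(h)$ for the singular series when $C=L_n$.

We need two cases of Siegel's formula, as proved by Weil \cite{weil}. Let
$G={\rm Sp}(n,1)$, with Haar measure giving $\G\backslash G$ volume~1. The
first case says that for $n\ge3$,
\begin{equation}
\label{eq-siegel}
\int_{\G\backslash G}\ \sum_{\substack{0\ne v\in L\\ |v|^2=h}}
\psi(g^{-1}v)\,dg
=\Sg_n(h)\,2^{n+1}\!\int_{\HH^{n+1}}\psi(v)\,\delta(|v|^2-h)\,dv .
\end{equation}

For the second, call a tuple $(e_1,\dots,e_r)$ of short roots primitive if
it is a basis of a module summand of $L$. Fix a Gram matrix of signature
$(r-1,1)$ and determinant $-d$. The primitive tuples with this Gram matrix
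form finitely many $\G$-orbits, with finite stabilizers. A random tuple
means one of these orbits, chosen with probability inversely proportional
to the order of the stabilizer. These tuples are locally equivalent at
every prime, by Witt's theorem \cite{first}, which applies because $\Hur$
has an element of trace~1. By strong approximation they account for the
whole genus of the complement $M$, with its cosets marked. Here $M$ is
definite, of rank $s=n+1-r$ and covolume $2^{-s}d^2$.

Now prescribe the inner products $\ip{e_1}v,\dots,\ip{e_r}v$, which
confines $v$ to a coset of $M$, and prescribe the norm of $v$. If the
projection of $v$ to $M\otimes\Q$ then has norm $m>0$, and $s\ge2$, the
expected number of such $v\in L$ is
\begin{equation}
\label{eq-genus}
\Sg\cdot\frac{(2\pi^2)^s\,m^{2s-1}}{(2s-1)!\,d^2}.
\end{equation}
Since $e_1$ splits off from $L$, the discriminant module of $M$ has $r-1$
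generators. So \eqref{eq-singular} holds with $l=s-r+1$.

Take independent random vectors, uniform on two spheres in $\HH^s$ whose
radii have product $m$. With $\nu=2s-1$, their inner product has density
$$
W_{\nu,m}(c)=\frac{\nu(\nu-1)}{\pi^2m^4}
\Bigl(1-\frac{|c|^2}{m^2}\Bigr)_+^{\nu-2}.
$$
Its Riemann sums are controlled by
$\eta_\nu(m)=\nu!\,/(\sqrt2\,\pi m)^\nu$, which is log-convex in $\nu$.

\begin{lemma}
\label{lem-poisson}
Let $\nu\ge13$, $W=W_{\nu,m}$ and $\eta=\eta_\nu(m)$. For any $c_0\in\HH$,
$$
\Bigl|\tfrac12\sum_{c\in c_0+\Hur}W(c)-1\Bigr|\le25\eta,\qquad
\Bigl|2\sum_{c\in c_0+\pp}W(c)-1\Bigr|\le25\cdot2^{\nu/2}\eta .
$$
\end{lemma}

\begin{proof}
The Fourier transform of $W$ at $\zeta$ is
$\nu!\,J_\nu(2\pi m|\zeta|)/(\pi m|\zeta|)^\nu$, and the Bessel function
satisfies $|J_\nu|\le1$. Apply Poisson summation, using
$\sum_{0\ne h\in\Hur}|h|^{-\nu}<25$.
\end{proof}

Represent points of quaternionic hyperbolic space $X$ by vectors of norm
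$-1$, with $\cosh\operatorname{dist}(x,x')=|\ip x{x'}|$. Let $\Delta$ be
the Laplacian. For a vector $v$ of norm~1 put $z=\ip xv$, $u=|z|^2$ and
$y=1+u$. Then $y$ is $\cosh^2$ of the distance from $x$ to the mirror
$v^\perp$. Let $\sigma$ be the measure $2^{n+1}\delta(|v|^2-1)\,dv$. For
fixed $x$, it gives $u$ the density
\begin{equation}
\label{eq-density}
c_n\,u(1+u)^{2n-1},\qquad c_n=(2\pi^2)^{n+1}/(2n-1)! .
\end{equation}
If $v,v'$ are chosen independently with given $z,z'$, then
$\ip v{v'}+\bar zz'$ has density $W_{2n-1,\sqrt{yy'}}$.

Let $n\ge4$. Apply \eqref{eq-siegel} to a short root $v$, and then to the
projection of a second short root $v'$ into $v^\perp\cong L_{n-1}$. This
shows that the mean of the sum of $\psi(v,v')$, over nonproportional short
roots with $\ip v{v'}=b$, is
\begin{equation}
\label{eq-pairs}
\tfrac12\,\Sg_n(1)\,\Sg_{n-1}(1-|b|^2)
\iint\psi(v,v')\,\delta(\ip v{v'}-b)\,d\sigma\,d\sigma .
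\end{equation}

Finally we describe the gap. Suppose the short roots form $N\le\infty$
equivalence classes. The stabilizer $H$ of one class has index $N$ in
$\G$. Given a function $f\ge0$ of $u$, write $f_v$ for the corresponding
function on $X$. Let $F$ be the sum of the $f_v$ over the chosen class,
and let $\mu$ be the mean of the sum over all short roots. Unfolding gives
\begin{equation}
\label{eq-unfold}
\int_{H\backslash X}F=\mu,\qquad
\|F\|^2=\int_{\G\backslash X}\ \sum_{v,v'\text{ equivalent}}f_vf_{v'} .
\end{equation}
For our choices of $f$ these converge, by \eqref{eq-siegel} and
\eqref{eq-pairs}. If $|b|>1$, each $\G$-orbit of pairs with inner product
$b$ contributes the same integral, divided by the order of its stabilizer.
The same holds for other bilinear expressions in $f_v$ and $f_{v'}$.

Kostant \cite{kostant} showed that for $n\ge2$, every nontrivial
irreducible spherical unitary representation of $G$ has eigenvalue at
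least $8n$ for $-\Delta$; see also \cite{corlette}. The spherical function
of eigenvalue $8n$ is $\cosh^{-2}r$, and it dominates the spherical
functions of all these representations. The projection of $F$ to the
constants has squared norm $\mu^2/N$, read as 0 if $N=\infty$. So, writing
$A_r$ for averaging over spheres of radius $r$,
\begin{align}
\label{eq-gap1}
\bigl((-\Delta-8n)F,F\bigr)&\ge-8n\mu^2/N
\qquad\text{(if $\Delta F\in L^2$)},\\
\label{eq-gap2}
\|A_rF\|^2&\le\mu^2/N+\bigl(\|F\|^2-\mu^2/N\bigr)\cosh^{-4}r .
\end{align}

\section{Dimensions four to seven}
\label{sec-low}

In these dimensions the mirrors are dense enough that
lemma~\ref{lem-near} can be fed directly into \eqref{eq-gap1}.

\begin{lemma}
\label{lem-middle}
If $4\le n\le7$ then all short roots are equivalent.
\end{lemma}

\begin{proof}
Take $f=e^{-10u}$, and put $a=2n-1$ and
$J=\int_0^\infty u(1+u)^ae^{-10u}\,du$. Then $\mu=\Sg_n(1)c_nJ$. Define
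$$
K(b)=(c_nJ)^{-2}\iint f_vf_{v'}\,\delta(\ip v{v'}-b)\,d\sigma\,d\sigma,
$$
and define $E(b)$ in the same way with $(-\Delta-8n)f_v$ in place of
$f_v$. These are continuous functions of $B=|b|$.

To evaluate $K$, take $b=B$ and use the variables $u_1=|z+z'|^2/2$ and
$u_2=|z-z'|^2/2$. We get
$$
K=\frac{a(a-1)}{\pi^2J^2}\iint u_1u_2\,e^{-10(u_1+u_2)}
\bigl(1-B^2-(B-1)u_1+(B+1)u_2\bigr)_+^{a-2}du_1\,du_2 .
$$
For $B\ge1$, shifting $u_2$ turns this into a sum of products of gamma
integrals. With $A=a+10(B-1)$ and $\kappa=a!/(4\pi^210^{a+2}J^2)$, the
result is
$$
K=\kappa B^{-3}P,\qquad P=(1+B)^ae^{-10(B-1)}(AB-1).
$$

Since $f_v(x)$ is a $G$-invariant function of $(x,v)$, we may replace
$\Delta$ by the Casimir operator acting on $v$. That operator is symmetric
with respect to $\sigma$. On functions of $B=|\ip v{v'}|$ it acts by the
same formula as the radial Laplacian of $X$ in the variable $\cosh r$,
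namely $(B^2-1)\partial^2+((4n+3)B-3/B)\partial$. Applying the adjoint
operator to the radial density $B^3K$ gives, for $B\ge1$,
\begin{gather*}
E=\kappa B^{-3}\Bigl(\frac{d}{dB}
\bigl[(1+B)^{a+1}e^{-10(B-1)}\Psi\bigr]-8nP\Bigr),\\
\Psi=(A^2+A+a)B-3A-3+3/B .
\end{gather*}
If $B\ge2$ then $A\ge17$, so $\Psi>0.9A^2B$ and $d\Psi/dB<2A^2B$. Also
$(a+1)/(1+B)<5$. So the expression in square brackets is decreasing, and
$E(B)<0$.

For orthogonal $v,v'$ the gradients of $u$ and $u'$ have inner product
$4uu'$, while $|\nabla u|^2=4u(1+u)$. Integration by parts therefore gives
$$
E(0)=\frac{a(a-1)}{\pi^2J^2}\int_0^\infty
\Bigl(\frac{40s^5}{3}-\frac{4ns^3}{3}\Bigr)(1+s)^{a-2}e^{-10s}\,ds .
$$
It also shows that proportional pairs contribute $T_*\,\mu^2/\Sg_n(1)$ to
the left side of \eqref{eq-gap1}, where
$$
T_*=\frac{24}{c_nJ^2}\int_0^\infty
u(1+u)^a\bigl(400u(1+u)-8n\bigr)e^{-20u}\,du .
$$
Let $T_t$ be $\frac12E(\sqrt t)$ times the number of elements of $\Hur$ of
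norm $t$. The values appear in table~\ref{tab-T}.

\begin{table}[ht]
\begin{tabular}{crrrrrrr}
$n$&$J$&$T_*$&$T_0$&$T_1$&$T_2$&$T_3$&$T_4$\\[3pt]
4&0.05111&3.0&0.0&$-25.2$&$-3.3$&$-1.9$&$-0.1$\\
5&0.10000&4.0&1.7&$-29.8$&$-4.7$&$-3.2$&$-0.2$\\
6&0.22252&6.7&4.9&$-34.1$&$-7.1$&$-6.0$&$-0.3$\\
7&0.57428&13.0&7.4&$-35.0$&$-10.7$&$-11.4$&$-0.8$
\end{tabular}
\bigskip
\caption{The terms in the proof of lemma~\ref{lem-middle}, rounded to the
digits shown.}
\label{tab-T}
\end{table}

All pairs with $B\le2$ are equivalent, and the equivalent pairs with $B>2$
contribute a nonpositive amount. So if $N\ge2$ then \eqref{eq-pairs} and
\eqref{eq-gap1} give
$$
T_*+\sum_{t=0}^4\Sg_{n-1}(1-t)\,T_t\ \ge\ -4n\,\Sg_n(1).
$$
By \eqref{eq-singular}, every singular series here lies between $0.93$ and
$1.07$. So the left side is less than $-24$, $-28$, $-31$, $-32$ in the
four cases, while the right side exceeds $-4.28n$. This contradiction
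shows that $N=1$.
\end{proof}

\section{Triangles of roots}
\label{sec-triangles}

Throughout this section $n\ge8$ and $\nu=2n-3$. For $|b|>1$, let $\e(b)$ be
the probability that a random primitive pair of short roots with inner
product $b$ is inequivalent. It is unchanged when $b$ is conjugated or
multiplied on either side by a unit. Lemma~\ref{lem-near} says that
$\e(2)=0$. We will bound $\e$ on one side of a triangle in terms of its
values on the other two. For this we need to know that most pairs lie in
about the same number of triangles.

\begin{lemma}
\label{lem-variance}
Let $(e_1,e_2)$ be a random primitive pair of determinant $-d$. Prescribe
the inner products of a short root $v$ with $e_1$ and $e_2$, in such a way
that its projection to their complement has norm $m>0$. Let $Y$ be the
number of these $v$ for which $(e_1,e_2,v)$ is primitive. Then $\EE Y>0$
and $\EE Y^2\le(1+V)(\EE Y)^2$, where
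$$
V=V(d,m)=5\cdot8^{4-n}+5\cdot2^{-\nu}+(170+6d^2)\,\eta_\nu(m).
$$
\end{lemma}

\begin{proof}
Let $M$ be the complement of the pair, $M'$ its dual, and $\bar v\in M'$
the projection of $v$. Let $Y'\ge Y$ count the $v$ without the condition
of primitivity. Put $\eta=\eta_\nu(m)$ and $\tau=4\cdot8^{4-n}$. By
\eqref{eq-genus}, $\EE Y'=\Sg\mu_0$, where $\mu_0=\sqrt2\,\pi/(d^2\eta)$.
Writing $\chi$ for the term $\chi(\frac12)$ of this singular series,
\eqref{eq-singular} gives $|\chi|\le2^{2-n}$ and
$|\Sg-1-\chi|\le\tau/64$.

The triple fails to be primitive just when $\bar v=\bar v_0\varpi$, with
$\bar v_0\in M'$ and $\varpi\in\Hur$ of prime norm $p$. Up to units there
are $p+1$ choices of $\varpi$, or one if $p=2$. Since
$M'/M\cong\Hur/d\Hur$, each choice confines $\bar v_0$ to at most $p^2$
cosets of $M$. Applying \eqref{eq-genus} with $m/p$ in place of $m$ gives
$$
\EE(Y'-Y)\le1.02\,\mu_0\Bigl(4\cdot2^{-\nu}
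+\sum_{p>2}(p+1)p^{2-\nu}\Bigr)\le4.3\cdot2^{-\nu}\mu_0 .
$$
Therefore
\begin{equation}
\label{eq-lower}
\EE Y\ge\mu_0\bigl(1+\chi-\tau/64-4.3\cdot2^{-\nu}\bigr)\ge0.983\,\mu_0 .
\end{equation}

Next, $\EE Y^2\le\EE YY'=\EE Y\cdot\EE_3Y'$, where $\EE_3$ denotes the
expectation over a random primitive triple $(e_1,e_2,v)$. We sort the
roots $v'$ counted by $Y'$ according to $c=\ip v{v'}\in\Hur$. Then
$\ip{\bar v}{\bar v'}=c-1+m$, which has absolute value at most $m$.
Equality means that $\bar v'$ is proportional to the primitive vector
$\bar v$, and this happens for at most 24 roots $v'$. For the other values
of $c$ we apply \eqref{eq-genus} to the triple, whose determinant is
$-dm$. The projection of $v'$ to its complement has norm
$m-|c-1+m|^2/m$. So
$$
\EE_3Y'\le24+\mu_0\sum_{c\in\Hur}\tfrac12\,\Sg_c\,W_{\nu,m}(c-1+m).
$$
Here $\Sg_c\le1+\chi_c+\tau$, where $\chi_c$ is the term of $\Sg_c$ at
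$\frac12$, and $|\chi_c|\le2^{4-n}$.

The parity of the norm of a vector depends only on its class in $L/L\pp$.
Also, primitivity implies that $c$ takes all values in $\Hur$ as $v'$ runs
over the relevant coset of $M$. It follows that $\chi_c$ depends only on
$c$ modulo $\pp$, and that its average over the four classes is $\chi$.
Both parts of lemma~\ref{lem-poisson} now apply, giving
\begin{align*}
\EE_3Y'&\le24+\mu_0\bigl((1+\tau)(1+25\eta)+\chi
+2^{4-n}\cdot25\cdot2^{\nu/2}\eta\bigr)\\
&\le\mu_0\bigl(1+\chi+\tau+(167+5.41\,d^2)\eta\bigr).
\end{align*}
Comparing with \eqref{eq-lower} gives $\EE_3Y'\le(1+V)\EE Y$.
\end{proof}

Given $b_1,b_2,b_3\in\Hur$ of norms greater than~1, consider triples of
short roots with $\ip{e_2}{e_3}=b_1$, $\ip{e_3}{e_1}=b_2$ and
$\ip{e_1}{e_2}=-b_3$. Their determinant is $-D$, where
$$
D=|b_1|^2+|b_2|^2+|b_3|^2-1+2\re(b_1b_2b_3).
$$
Suppose $D>0$. Then lemma~\ref{lem-variance} applies to each side of the
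triangle, with $d=|b_l|^2-1$ and $m=D/d$. The longest side gives the
largest value of $V(d,m)$.

\begin{lemma}
\label{lem-triangle}
Suppose $V_0$ is at least this largest value, and that $\e(b_1)$ and
$\e(b_2)$ are at most $s^2V_0$, where $s\ge0$. Then $\e(b_3)\le s'^2V_0$,
where
$$
s'=\tfrac12+\sqrt{\tfrac14+2s(s+1)} .
$$
\end{lemma}

\begin{proof}
Choose a random primitive triple. Each of its sides is a primitive pair,
whose distribution has density $Y/\EE Y$ relative to that of a random
pair. By lemma~\ref{lem-variance} and the Cauchy--Schwarz inequality, the
probability that side $l$ is an inequivalent pair differs from $\e(b_l)$
by at most $\sqrt{V_0\,\e(b_l)}$. If the third side is inequivalent then
so is one of the others. Therefore
$$
\e(b_3)-\sqrt{V_0\,\e(b_3)}\le2(s^2+s)V_0 ,
$$
and the claim follows.
\end{proof}

\begin{lemma}
\label{lem-most}
If $8\le n\le32$ and $2<|b|\le88$ then $\e(b)<1/3$.
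\end{lemma}

\begin{proof}
Starting from $s_0=0$, iterate $s\mapsto s'$ to get an increasing sequence
$s_1,s_2,\dots$. One finds $s_5<12.5$ and $s_8<41$. We will apply
lemma~\ref{lem-triangle} five times in succession when $n\le9$, and eight
times when $n\ge10$. Table~\ref{tab-triangles} gives all steps but the
last. By the symmetries of $\e$, the sides $b_1,b_2$ in each row have been
treated in an earlier step, or equal~2.

\begin{table}[ht]
\begin{tabular}{cccccrr}
&step&$b_1$&$b_2$&$b_3$&$d$&$m$\\[3pt]
$n=8,9$&1&2&2&3&8&5\\
&2&3&3&4&15&7\\
&2&3&3&5&24&$11/2$\\
&3&5&5&10&99&$59/9$\\
&4&10&10&25&624&$28/3$\\[6pt]
$10\le n\le32$&1&2&2&$2+i$&4&7\\
&2&$2-i$&$2-j$&$\beta$&6&7\\
&3&$\beta$&$\bar\beta$&3&8&8\\
&4&3&3&4&15&7\\
&5&4&4&6&35&$37/5$\\
&6&6&6&12&143&$83/11$\\
&7&12&12&25&624&13
\end{tabular}
\bigskip
\caption{The triangles used in lemma~\ref{lem-most}. Here $\beta=2+i+j-k$,
and $d$ and $m$ refer to the longest side.}
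\label{tab-triangles}
\end{table}

For the last step, scale $b$ as in \eqref{eq-unit}. Take $b_3=b$ and
$b_1=b_2=A$, with $A\in\{3,4,25\}$ chosen as follows. In each case
$D=|b|^2-1+2A^2(1+\re b)$.

If $5\le|b|^2\le8$ then $\re b\ge2$, and we take $A=3$. If
$9\le|b|^2\le18$ then $\re b\ge5/2$, and we take $A=4$. In both cases
every side has $d\le17$ and $m\ge7$. If $|b|^2\ge19$ then $\re b\ge7/2$,
and we take $A=25$. The first two sides then have $d=624$ and $m\ge9$. The
third has $d\le7743$ and $m\ge1+1250/(88\sqrt2)>11$.

It remains to bound $(170+6d^2)\eta_\nu(m)$ for the pairs $(d,m)$ in the
table, and for $(17,7)$, $(624,9)$ and $(7743,11)$. By log-convexity we
need only check the ends of each range of $n$. We have
\begin{gather*}
\eta_{13}(m)<23.7\,m^{-13},\qquad \eta_{15}(m)<253\,m^{-15},\\
\eta_{17}(m)<3500\,m^{-17},\qquad
\eta_{61}(m)<4.5\cdot10^{-8}\,(7/m)^{61}.
\end{gather*}
For $n=8,9$ the quantity is less than $2.5\cdot10^{-4}$, the worst case
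being $(7743,11)$ with $n=8$. So we may take $V_0=2.1\cdot10^{-3}$, and
$\e(b)\le s_5^2V_0<0.33$. For $10\le n\le32$ it is less than $10^{-4}$, the
worst case being $(17,7)$ with $n=32$. So we may take
$V_0=1.6\cdot10^{-4}$, and $\e(b)\le s_8^2V_0<0.27$.
\end{proof}

\section{Generation of $\aut L_n$ by reflections}
\label{sec-gen}

\begin{lemma}
\label{lem-large}
If $8\le n\le32$ then all short roots are equivalent.
\end{lemma}

\begin{proof}
Let $f$ be the characteristic function of $7\le y\le8$, and put
$\eta=\eta_{2n-1}(7)$. In our range $\eta<10^{-6}$, and
\eqref{eq-density} gives $\mu>1/\eta$. We bound $\|F\|^2$ by including all
pairs in \eqref{eq-unfold}. The proportional ones contribute $24\mu$. For
the others we use \eqref{eq-pairs}, and apply lemma~\ref{lem-poisson} to
the sum over $b$ for each fixed $z,z'$. Since
$\Sg_{n-1}(h)\le1.01\,\Sg_n(1)$ by \eqref{eq-singular}, we get
$$
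\|F\|^2\le24\mu+1.01(1+25\eta)\mu^2\le1.1\,\mu^2 .
$$
Choose $r$ with $\cosh^2r=2$. If $N\ge2$ then \eqref{eq-gap2} gives
\begin{equation}
\label{eq-upper}
\|A_rF\|^2\le\bigl(\tfrac38+\tfrac{1.1}4\bigr)\mu^2=0.65\,\mu^2 .
\end{equation}

On the other hand, $A_rF$ is obtained from the nonnegative function $A_rf$
just as $F$ is from $f$, with the same value of $\mu$. The function
$A_rf_v$ vanishes beyond distance $r_0$ from the mirror of $v$, where
$\cosh r_0=4+\sqrt7$. So the only pairs that contribute to
\eqref{eq-unfold} have $|\ip v{v'}|\le\cosh2r_0<88$.

Fix such an inner product $b$. If $|b|\le2$ then all the pairs are
equivalent. Otherwise write $v'=vb+w$ with $w\in v^\perp\cong L_{n-1}$.
The pair is primitive just if $w$ is. By \eqref{eq-siegel}, the total
weight of the orbits of vectors of norm $-d$ in $L_{n-1}$ is proportional
to $\Sg_{n-1}(-d)\,d^{2n-1}$. So the imprimitive pairs have a share of at
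most $1.01\sum_p(p+1)p^{1-2n}<0.001$. By lemma~\ref{lem-most}, the
equivalent pairs have a share of at least $0.999\cdot\frac23=0.666$.
Summing over $b$ and using the Cauchy--Schwarz inequality gives
$$
\|A_rF\|^2\ge0.666\int_{\G\backslash X}\Bigl(\sum_vA_rf_v\Bigr)^2
\ge0.666\,\mu^2 ,
$$
where the sum is over all short roots. This contradicts \eqref{eq-upper},
so $N=1$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{main}]
We show that $R=\G$ by induction on $n$. By lemmas~\ref{lem-small},
\ref{lem-middle} and~\ref{lem-large}, $R$ is transitive on short roots. So
it is enough to show that $R$ contains the stabilizer of one of them. If
$n=1$, the stabilizer of $(0,1)$ consists of the $s_{w,u}$ with $w=(1,0)$.
These lie in $R$ by lemma~\ref{lem-negative}, applied with the short root
$(-1,1+i)$. If $n>1$ then the stabilizer is $\aut L_{n-1}$. By induction
this is generated by reflections in short and long roots of $L_{n-1}$, and
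these extend to reflections of $L_n$ that lie in $R$.
\end{proof}

\begin{remark}
The quaternions matter in two places. Lemma~\ref{lem-heisenberg} uses a
unit $\xi$ for which $\xi-1$ is also a unit, and $\Z$ has no such unit.
The gap \eqref{eq-gap1} is a form of property~(T), which holds for neither
${\rm SO}(n,1)$ nor ${\rm SU}(n,1)$.
\end{remark}

\begin{remark}
We do not claim that 32 is sharp. However, the argument cannot reach all
dimensions: the first triangle has $m=7$, and $\eta_{2n-3}(7)>1$ once
$n\ge43$. Whether quaternionic hyperbolic reflection groups of finite
covolume exist in arbitrarily large dimension remains open.
\end{remark}

\end{document}
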